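\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{setting}[theorem]{Setting}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\sE}{\mathcal{E}}
\newcommand{\sG}{\mathcal{G}}
\newcommand{\sJ}{\mathcal{J}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\simq}{\sim_{\mathbb{Q}}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}

\title{Effective base point freeness for $3$-folds in characteristic $p>5$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that there is one integer $m$ such that $|mL|$ is base point free whenever $L$ is a nef Cartier divisor on a projective klt threefold pair $(X,B)$ in characteristic $p>5$ and $L-(K_X+B)$ is nef and big. The divisor $L$ need not be big. The ground field is arbitrary, except that it must be perfect when $L\equiv 0$. Along the way we bound the torsion in the Picard groups of threefolds of Fano type.
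\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $(X,B)$ be a projective klt pair and $L$ a nef Cartier divisor with $L-(K_X+B)$ nef and big. In characteristic zero, Koll\'ar \cite{Kol93} showed that $|mL|$ is base point free for an $m$ depending only on $\dim X$. For threefolds in characteristic $p>5$, the Log Minimal Model Program (LMMP) shows that $L$ is semi-ample. This was proved over algebraically closed fields in \cite{Bir16,BW17}, for big $L$ over any field in \cite{DW22}, and in general by Waldron \cite[Theorem 1.1]{Wal}. These proofs pass through Keel's theorem and do not control $m$. If the field is perfect and $L\not\equiv0$, then every sufficiently large $m$ works \cite{Ber21,ABL22}, but the threshold depends on $X$ and $L$. Effective results for surfaces can be found in \cite{DCF15,Wit17}.

Our main result makes Waldron's theorem uniform.

\begin{theorem}[Effective base point free theorem]\label{thm:main}
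There is a positive integer $m$ with the following property. Let $(X,B)$ be a three dimensional klt pair with $\mathbb{R}$-boundary, projective over a field $K$ of characteristic $p>5$. Let $L$ be a nef Cartier divisor such that $L-(K_X+B)$ is nef and big. If $K$ is imperfect, assume that $L\not\equiv 0$. Then $|mL|$ is base point free.
\end{theorem}

The integer $m$ is independent of $K$ and $p$. No bound is imposed on volumes, Cartier indices, log discrepancies or the coefficients of $B$. We have not been able to treat $L\equiv0$ over an imperfect field, and this is the only case missing from the analogue of Koll\'ar's theorem for threefolds with $p>5$.

The larger part of the work concerns divisors which are not big. The numerically trivial case amounts to the following.

\begin{theorem}[Boundedness of torsion]\label{thm:torsion}
The order of the torsion subgroup of $\Pic(X)$ is bounded by an absolute constant, as $X$ ranges over the threefolds of Fano type over algebraically closed fields of characteristic $p>5$.
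\end{theorem}

For $p$ above an unspecified constant, this group vanishes by the Kawamata--Viehweg vanishing theorem in the recent preprint of Jiang \cite{Jia26}, which follows work of J.~Liu on Fano threefolds in large characteristic. We do not use those results.

\subsection{Outline of the proof}
In Section \ref{sec:cartier} we prove effective freeness for an ample divisor carrying enough $p^{-e}$-linear maps. The starting point is a bound on Seshadri constants, obtained by running the bootstrap argument of Demailly \cite{Dem93} and Ein--Lazarsfeld--Nakamaye \cite{ELN96} with Frobenius roots in place of derivatives. In Section \ref{sec:descent} we descend $L$ to a Cartier divisor $A$ on the base $Z$ of its semi-ample fibration, following \cite{Ber21,HW19,BK23}.

The main difficulty is then that $B$ may be wild, so that neither $F$-purity nor the usual canonical bundle formula is available. When $\dim Z\geq2$, Section \ref{sec:boundary} uses the cone theorem to trade the small coefficients of $B$ for a bounded multiple of $A$. When $Z$ is a curve, Section \ref{sec:curve} bounds the genus of a cover of bounded degree in terms of $\deg A$. When $Z$ is a point, Section \ref{sec:torsion} reduces to a birational boundedness statement, whose proof is modelled on Birkar's strategy in \cite{Bir19}. Section \ref{sec:end} deals with general ground fields.

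\section{Preliminaries}

Until Section \ref{sec:end}, the ground field $K$ is $F$-finite and separably closed of characteristic $p>5$. Varieties are integral and projective over $K$, but may be geometrically non-reduced. Boundaries have rational coefficients, and $q$ denotes a power of $p$. A number is \emph{bounded} if an absolute constant bounds it. Given $X\to W$ and $\eta\in W$, a property holds \emph{over $\eta$} if it holds after base change to $\Spec\sO_{W,\eta}$. We often use one letter for a divisor and its pullbacks.

\subsection{Log minimal model program}
We use log resolutions, Bertini theorems for ample divisors, terminal models and the LMMP as in \cite{Tan18a,DW22,BMP23,Wal}. Thus, in dimension at most three, a $\bQ$-factorial klt pair has a terminating MMP over any projective base. So does a $\bQ$-factorial dlt pair which is pseudo-effective over a base of positive dimension. If $X$ is $\bQ$-factorial and $\Delta\geq0$, there is a \emph{dlt modification} $\pi\colon Y\to X$. It satisfies $\pi^*(K_X+\Delta)=K_Y+\Delta_Y+E$, where $(Y,\Delta_Y)$ is $\bQ$-factorial and dlt, $E\geq0$, and $\lfloor\Delta_Y\rfloor$ contains the exceptional divisors and the support of $E$.

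\begin{theorem}[{\cite[Theorems 1.1 and 2.9]{Wal}}]\label{thm:cone}
Let $(X,B)$ be a $\bQ$-factorial dlt pair of dimension at most three and $A$ a nef Cartier divisor.
\begin{enumerate}
\item If $(X,B)$ is klt and $A-(K_X+B)$ is nef and big, then $A$ is semi-ample.
\item Every $(K_X+B+6A)$-negative extremal ray is spanned by an $A$-trivial curve.
\end{enumerate}
\end{theorem}

We need the usual tie breaking in the following form.

\begin{lemma}\label{lem:tie}
Let $X\to W$ be a contraction from a $\bQ$-factorial threefold, and let $\eta\in W$. Let $\Delta_0,\Delta_1\geq0$ satisfy $K_X+\Delta_i\sim_{\bQ,W}0$, with $\Delta_0$ big. Suppose that, over $\eta$, $(X,\Delta_0)$ is klt and $(X,\Delta_1)$ is not lc. Then for some $0<\lambda<1$ there is $0\leq\Delta\simq(1-\lambda)\Delta_0+\lambda\Delta_1$ such that the following hold over $\eta$.
\begin{enumerate}
\item $(X,\Delta)$ is lc with a unique lc place $S$, and $S$ has negative log discrepancy for $(X,\Delta_1)$.
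\item On any $\bQ$-factorial model $Y$ over $W$ which contains $S$ and extracts no other divisor, there is a plt pair $(Y,S+\Delta')$ with $-(K_Y+S+\Delta')$ ample over $W$.
\end{enumerate}
\end{lemma}
\begin{proof}
On a log resolution, replace a small part of $\Delta_0$ by a general ample divisor $H$ plus a small effective divisor with general coefficients. Taking $\lambda$ to be the lc threshold gives (1). The image of $H$ on $Y$ is equivalent to an ample divisor plus an effective divisor not containing $S$, which gives (2).
\end{proof}

\subsection{Vanishing theorems}

\begin{theorem}\label{thm:dp}
Let $S$ be a surface of del Pezzo type over a field of characteristic $p>5$.
\begin{enumerate}
\item If $(S,\Delta)$ is klt, $D$ is a Weil divisor and $D-(K_S+\Delta)$ is nef and big, then $H^i(S,D)=0$ for $i>0$ \cite[Theorem 1.1]{Bhu25}.
\item Numerically trivial Cartier divisors on $S$ are trivial \cite[Theorem 1.3]{BT22}.
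\item If $S$ is regular and $-K_S$ is ample, then $S$ is geometrically canonical over $H^0(S,\sO_S)$ \cite[Theorem 1.6]{BT22}.
\end{enumerate}
\end{theorem}

The relative form of (1) holds for surfaces over a base of positive dimension \cite[Theorem 3.3]{Tan18a}. Bhutani \cite{Bhu25} also proves Grauert--Riemenschneider vanishing for dlt threefolds with $p>5$. So if $(Y,S)$ is a $\bQ$-factorial plt threefold pair and $D$ is a Weil divisor, \cite[Lemma 5 and Theorem 19]{BK23} show that $S$ is normal, $\sO_Y(D)$ is Cohen--Macaulay, and there is an exact sequence
\begin{equation}\label{eq:res}
0\to\sO_Y(D-S)\to\sO_Y(D)\to\sO_S(G)\to0,
\end{equation}
where $G\simq D|_S-\Theta$ for some $0\leq\Theta\leq\Diff_S(0)$.

\subsection{Frobenius splittings}
Call a coefficient \emph{admissible} if it is standard, that is of the form $1-1/r$ with $r\in\mathbb{N}$, or lies in $(5/6,1)$.

\begin{lemma}\label{lem:Freg}
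\begin{enumerate}
\item A klt log Fano curve with admissible coefficients over an $F$-finite field is globally $F$-regular.
\item Let $Y\to T$ be a contraction from a normal surface to an $F$-finite local scheme, and $E$ a curve in the closed fibre. Suppose that $(Y,E+\Delta)$ is plt, $-(K_Y+E+\Delta)$ is ample and $\Diff_E(\Delta)$ has admissible coefficients. Then $(Y,bE+\Delta)$ is globally $F$-regular for $0\leq b<1$.
\end{enumerate}
\end{lemma}
\begin{proof}
In (1) the curve is a smooth conic over its field of constants. The boundary points have degree at most three, so they are separable. Geometrically there are at most two points, or three with coefficients $(\frac12,\frac12,c)$ with $c<1$ or $(\frac12,\frac23,c)$ with $c\leq\frac45$. These pairs are globally $F$-regular for $p>5$ by \cite{Wat91}; see also \cite[Proposition 5.5]{ST20}. Part (2) follows by inversion of $F$-adjunction, in which Serre vanishing lifts splittings from $E$; see \cite[Section 3]{HX15} and \cite[Lemma 2.7]{CTW17}.
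\end{proof}

Applying (2) to a plt blow-up recovers the fact that klt surface pairs with standard coefficients are strongly $F$-regular.

\section{Cartier maps}\label{sec:cartier}

The aim of this section is Theorem \ref{thm:finite}. Let $X$ be a variety of dimension $n$ and $L$ an ample Cartier divisor, and put $R_m=H^0(X,mL)$. We view sections as functions through a local trivialisation. Lemmas \ref{lem:jets} and \ref{lem:centre} and Proposition \ref{prop:boot} also allow $L$ to be an ample $\bQ$-Cartier Weil divisor on a normal variety, Cartier at the point in question.

\begin{definition}
A \emph{Cartier map of weight $a$}, for an integer $a\geq0$, is a homomorphism $\phi\colon F^e_*\sO_X(aL)\to\sO_X(aL)$ with $e>0$. For a power $q$ of $p^e$ we write $\phi_q$ for the corresponding iterate. It sends $R_{a+mq}$ to $R_{a+m}$.
\end{definition}

On a normal variety such maps correspond to sections of $(p^e-1)(aL-K_X)$. In general they extend to the normalisation and preserve the conductor \cite[Section 1.2]{BrK05}. Premultiplying an iterate by a section raises the weight to any larger value, and can be done keeping surjectivity at a given point.

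The first lemma is a version of the criterion of Musta\c{t}\u{a} and Schwede \cite{MS14}. Here $\varepsilon$ is the Seshadri constant.

\begin{lemma}\label{lem:jets}
Let $\bar x$ be a smooth closed point of $(X_{\overline K})_{\mathrm{red}}$ with image $x\in X$, and suppose $\varepsilon(NL,\bar x)>n$. For fixed $a$ and $q\gg0$, the space $R_{a+Nq}$ generates $\sO_{X,x}$ as a module over the subring of $q$-th powers.
\end{lemma}
\begin{proof}
The maximal ideal $\fm$ of $\bar x\in X_{\overline K}$ has $n$ generators modulo nilpotents, so $\fm^{nq+r}\subset\fm^{[q]}$ for a fixed $r$. By Serre vanishing on the blow-up of $\bar x$, the space $R_{a+Nq}\otimes\overline K$ surjects onto $\sO_{\bar x}/\fm^{[q]}$. Conclude by Nakayama's lemma and faithful flatness.
\end{proof}

\begin{proposition}\label{prop:boot}
Let $x$ be a smooth $K$-point, and let $\phi$ be a Cartier map of weight $a$ whose associated section is non-zero at $x$. Let $N$ be the least positive integer with $\varepsilon(NL,x)>n$, and put $t=N+a$. For each integer $\nu\geq n$ there is a subspace $W_\nu\subset R_{2t}$, generating an ideal $\fb_\nu\subset\fm_x^{\nu-n+1}$ of $\sO_{X,x}$, with the following properties. If a minimal prime of $\fb_\nu$ defines a subvariety $Z$ of dimension $d\geq1$, then
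\begin{enumerate}
\item $(tL)^d\cdot Z\leq(2\nu)^n$;
\item every $s\in R_{2t}$ with $\ord_xs>2\nu$ has $\ord_Zs\geq\frac1\nu\ord_xs$.
\end{enumerate}
If $N\geq a+2$, then such a $Z$ exists for $\nu=5n$.
\end{proposition}
\begin{proof}
Put $V_q=\{s\in R_{tq}\mid\ord_xs\geq\nu q\}$. The ideal $\phi_q(V_q\sO_{X,x})$ is the smallest ideal whose $q$-th Frobenius power contains $V_q$ \cite{BMS08}. These ideals increase with $q$, so they stabilise to an ideal $\fb=\fb_\nu$, and $V_q\subset\fb^{[q]}$. We have $\fb\subset\fm_x^{\nu-n+1}$ because $\fm_x^{\nu q}\subset(\fm_x^{\nu-n+1})^{[q]}$. By Lemma \ref{lem:jets}, for $q\gg0$ the ideal $\fb$ is generated by the span $W_\nu\subset R_{2t}$ of $\phi_q(V_q\cdot R_{a+Nq})$.

For (1), let $c=n-d$. If $c=0$ then $V_q=0$, so $(tL)^n\leq\nu^n$. Otherwise choose $f_1,\dots,f_c\in W_\nu$ which are algebraically independent over $K(Z)$ in the fibre cone $\bigoplus\fb^j/\fm_Z\fb^j$, formed at the generic point of $Z$. For each $0\leq j<q/2$, choose a maximal set of elements $g\in R_{t(q-2j)}$ with linearly independent restrictions to $Z$. The products $f^Ig\in R_{tq}$ with $|I|=j$, taken over all $j$, are linearly independent modulo $\fb^q$: look at the smallest $j$ in a relation. Hence they are independent modulo $V_q$. Their number is asymptotic to
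\[
\sum_{j<q/2}\frac{j^{c-1}}{(c-1)!}\,\frac{(q-2j)^d}{d!}\,(tL)^d\cdot Z\ \sim\ \frac{q^n}{2^c\,n!}\,(tL)^d\cdot Z.
\]
As $V_q$ has codimension at most $\binom{\nu q+n-1}{n}$, this proves (1).

For (2), let $\mu=\ord_xs$. For $q\gg0$, the product of $s^{\lceil\nu q/\mu\rceil}$ with a suitable section not vanishing at $x$ lies in $V_q\subset\fb^q$. Let $q\to\infty$.

Finally, suppose that $\fb_{5n}$ is $\fm_x$-primary and $N\geq2$. Intersecting curves through $x$ with members of $W_{5n}$ gives
\[
\frac{4n+1}{2(N+a)}\leq\varepsilon(L,x)\leq\frac n{N-1},
\]
and so $N<a+2$.
\end{proof}

\begin{corollary}\label{cor:generic}
Suppose that $L$ is Cartier and has a non-zero Cartier map of weight $a$. If $N\geq a+1+(10n)^n$ and $q\gg0$, then $R_{a+Nq}$ spans $K(X)$ over $K(X)^q$.
\end{corollary}
\begin{proof}
We may assume $n\geq1$. Let $X^\nu$ and $\overline X$ be the normalisations of $X$ and $(X_{\overline K})_{\mathrm{red}}$. The divisor $K_{X^\nu}|_{\overline X}-K_{\overline X}$ is linearly equivalent to an effective one \cite[Theorem 4.2]{Tan18b}, so $\overline X$ also has a non-zero Cartier map of weight $a$. Apply Proposition \ref{prop:boot} at a general point $x\in\overline X$. Since $L^d\cdot Z\geq1$, the least integer appearing there is at most $\max\{a+1,(10n)^n\}$. Now apply Lemma \ref{lem:jets}.
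\end{proof}

Next we create $F$-pure centres, by the method of Cascini, Tanaka and Xu \cite{CTX15}.

\begin{lemma}\label{lem:centre}
Let $\phi$ be a Cartier map of weight $a$ which is surjective at the generic point $\eta$ of a subvariety $Z$. Let $f_1,\dots,f_c\in R_b$ be a system of parameters at $\eta$. Then there is a Cartier map $\psi=\phi_q(g\,\cdot\,)$ of weight $a+cb+1$ which is surjective at $\eta$ and preserves the ideal of $Z$. If $X$ is regular at $\eta$ and every $f_i$ lies in $\fm_\eta^k$, the weight can be taken to be $a+\lceil cb/k\rceil+1$.
\end{lemma}
\begin{proof}
The set $I=\{g\mid\phi_q(g\sO_\eta)\subset\fm_\eta\}$ is a proper ideal containing $\fm_\eta^{[q]}$. Let $g_1\notin I$ be a monomial in the $f_i$ of maximal degree. This degree is at most $cq$, and at most $cq/k$ in the second case. Fix sections generating $\fm_\eta$, and let $g_2$ be a monomial in these of maximal degree with $g_1g_2\notin I$. Its degree is bounded independently of $q$, since $g_1f_i\in I$ for all $i$. By construction $g_1g_2\fm_\eta\subset I$. For $q\gg0$, take $g=g_1g_2g_3$, where $g_3$ does not vanish at $\eta$ and has the degree required by the weight.
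\end{proof}

\begin{theorem}\label{thm:Fpure}
There is an integer $m_n>0$, depending only on $n$, with the following property. Let $\phi$ be a Cartier map of weight one with image $\sJ\otimes\sO_X(L)$. Then the sections of $\sJ\otimes\sO_X(m_nL)$ have no common zero on the open set $U$ where $\phi$ is surjective.
\end{theorem}
\begin{proof}
Let $B_b\subset U$ be the common zero locus of $H^0(\sJ\otimes\sO_X(bL))$, and let $Z$ be the closure of one of its components. Lemma \ref{lem:centre} gives a map $\psi$ of weight $a\leq nb+2$ which induces a non-zero Cartier map on $Z$. Let $N\geq a+1+(10n)^n$ and $q\gg0$. By Corollary \ref{cor:generic} and Serre vanishing, the restrictions of $R_{a+Nq}$ span $K(Z)$ over $K(Z)^q$. So some element of $\psi_q(R_{a+Nq})$ is non-zero on $Z$, and $Z\cap U\not\subset B_{a+N}$. Thus if $B_b\neq\emptyset$, then $\dim B_{b'}<\dim B_b$ for every multiple $b'\geq2nb+5+(10n)^n$ of $b$. Start with $b=1$ and repeat $n+1$ times.
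\end{proof}

Klt threefolds need not be $F$-pure, so we must also deal with finitely many points at which no Cartier map is surjective.

\begin{lemma}\label{lem:koszul}
Let $\sG$ be a coherent sheaf on a projective scheme $P$, and let $T$ be the base scheme of a linear subsystem of $|H|$. Suppose that $H^i(\sG(-jH))=0$ for $i>0$ and $0\leq j\leq\dim P$. If $T$ is finite, then $H^0(\sG)\to H^0(\sG|_T)$ is surjective. If $\dim T\leq3$, then $H^i(\sG|_T)=0$ for $i\geq2$.
\end{lemma}
\begin{proof}
Tensor the Koszul complex of the system with $\sG$. Its hypercohomology $\mathbb H^i$ vanishes for $i>0$, and $\mathbb H^0$ is a quotient of $H^0(\sG)$. Its homology is supported on $T$, so $\mathbb H^i\to H^i(\sG|_T)$ is surjective when $i+2>\dim T$.
\end{proof}

\begin{theorem}\label{thm:finite}
Suppose that $n\leq3$, and that at every non-closed point of $X$ some Cartier map of weight one is surjective. Then a bounded multiple of $L$ is base point free.
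\end{theorem}
\begin{proof}
Write $\sG(m)$ for $\sG\otimes\sO_X(mL)$. Finitely many of the maps are jointly surjective on an open set $U$ with finite complement. A sum of high iterates gives a map $\sE\to\sO_X$, surjective on $U$, where $\sE$ is a sum of copies of $(F^e_*\sO_X(1))(-1)$. By Serre vanishing we may assume that
\[
H^i(\sE(m))=0\quad\text{for } i>0 \text{ and } m\geq2.
\]
Let $\sJ\subset\sO_X$ be the image. By Theorem \ref{thm:Fpure}, the base scheme $T$ of $H=bL$ is finite and disjoint from $U$ for a bounded $b$. Only these facts are used below, so we extend the ground field to $\overline K$.

\emph{Step 1: Embedding $U$.}
By Lemma \ref{lem:koszul}, $\sJ(m)$ is globally generated along $T$ for $m\geq m_0=3b+2$. Let $m>m_0$ be a multiple of $b$, and suppose that $|mL|$ contracts a curve $C$. The base ideal of $|mL|$ contains $\sJ$, and has colength $mL\cdot C$ on the normalisation of $C$. In particular $C$ meets $T$, so some section of $\sJ(m_0)$ is non-zero on $C$. This bounds the colength by $m_0L\cdot C$, a contradiction. After enlarging $b$, we may therefore assume that $|H|$ contracts no curve.

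If $\xi\subset U$ has length two, the members of $|2H|$ containing $\xi$ now have finite base scheme. By Lemma \ref{lem:koszul}, for $m\geq6b+2$ the sheaf $\sE(m)$ is globally generated on $U$ and $|mL|$ separates $\xi$. Enlarging $b$ again, we may assume that $|H|$ defines a monomorphism on $U$.

\emph{Step 2: Vanishing.}
Let $T'\subset X\times X$ be the zero scheme of the sections $s\boxtimes s'-s'\boxtimes s$ for $s,s'\in H^0(H)$. It agrees with the diagonal on $U\times U$. So $\dim T'\leq3$, and away from a finite set the diagonal is open and closed in $T'$. Apply Lemma \ref{lem:koszul} and the K\"unneth formula to twists of $\sE\boxtimes\sE$. Since finite sets do not affect $H^i$ for $i\geq2$, we get $H^i(\sE^{\otimes2}(m))=0$ for $i\geq2$ and $m$ beyond a bounded value. Likewise $H^3(\sE^{\otimes3}(m))=0$, because a bounded twist of $\sE$ is generically generated.

The bar complex $\sE^{\otimes3}\to\sE^{\otimes2}\to\sE\to\sJ\to0$ is exact on $U$. Hence the kernel of $\sE(m)\to\sJ(m)$ has no cohomology in degrees at least two. So $\sJ(m)$ and $\sO_X(m)$ have no higher cohomology for $m$ beyond a bounded value. Lemma \ref{lem:koszul}, applied to $\sO_X(m)$ and $|H|$, completes the proof.
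\end{proof}

\section{Descent}\label{sec:descent}

We now descend $L$ as a Cartier divisor. Over perfect fields this is due to Bernasconi \cite{Ber21} together with \cite{ABL22}. The vanishing in case (2) below also appears in \cite{Jia26}.

\begin{lemma}\label{lem:lift}
Let $g\colon Y\to Z$ be a contraction and $(Y,S+\Delta)$ a $\bQ$-factorial plt threefold pair. Assume that $-(K_Y+S+\Delta)$ is $g$-ample, that $g(S)$ is a closed point $z$, and that either
\begin{enumerate}
\item $-S$ is $g$-nef, or
\item $Z$ is a point and $S$ is ample.
\end{enumerate}
Then any Cartier divisor $L\equiv_Z0$ on a resolution of $Y$ is trivial over a neighbourhood of $z$.
\end{lemma}
\begin{proof}
The divisor $L$ is the pullback of its image $L_Y$. Since klt surface singularities are rational, $L_Y$ is Cartier outside a finite set, and its restriction to $S$ extends to a Cartier divisor. Apply \eqref{eq:res} to $L_Y-jS$, obtaining quotients $\sO_S(G_j)$ with $G_j\equiv-jS|_S-\Theta_j$. By Theorem \ref{thm:dp}(2) we have $G_0\sim0$. For $j\geq1$ we have $H^1(S,G_j)=0$ by Theorem \ref{thm:dp}(1), applied to $G_j$ in case (1) and to $K_S-G_j$ in case (2).

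It follows that $R^1g_*\sO_Y(L_Y-S)$ vanishes at $z$. In case (1) use the theorem on formal functions, as $S$ is the whole reduced fibre. In case (2) use $H^1(Y,L_Y-jS)=0$ for $j\gg0$. So near the fibre $L_Y$ is linearly equivalent to an effective divisor not containing $S$. Being numerically trivial, this divisor misses the fibre.
\end{proof}

\begin{proposition}\label{prop:descent}
Let $X\to Z$ be a contraction with $\dim Z\geq1$. Let $(X,B)$ be a $\bQ$-factorial klt threefold pair with $B$ big and $K_X+B\sim_{\bQ,Z}0$. Then any Cartier divisor $L\equiv_Z0$ on a resolution of $X$ is linearly equivalent to the pullback of a Cartier divisor on $Z$.
\end{proposition}
\begin{proof}
Fix a closed point $z\in Z$. We construct a plt model as in \cite{GNT19}. On a log resolution, add to $B$ a large multiple of the divisor defined by $\fm_z$, and absorb the complementary relatively free divisor into a general ample part of $B$. This gives $\Delta_1\sim_{\bQ,Z}B$ which is not lc over $z$ and is klt away from the fibre. Apply Lemma \ref{lem:tie} to $B$ and $\Delta_1$, extract $S$, and run a $(-S)$-MMP over $Z$. This does not contract $S$, and it ends with $-S$ nef because $S$ does not dominate $Z$. Now use Lemma \ref{lem:tie}(2) and Lemma \ref{lem:lift}(1).
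\end{proof}

In the next two sections we work in the following situation.

\begin{setting}\label{set}
$f\colon X\to Z$ is a contraction, $A$ is an ample Cartier divisor on $Z$, and $(X,B)$ is a $\bQ$-factorial klt threefold pair with $B$ big and $K_X+B\simq f^*A$.
\end{setting}

\section{Removing the boundary}\label{sec:boundary}

The aim of this section is to verify the hypothesis of Theorem \ref{thm:finite} for a bounded multiple of $A$. The idea is to compare $K_X+B$ with a minimal model of $K_X+(1+\delta)B$, for a small absolute constant $\delta$.

\begin{proposition}\label{prop:remove}
In Setting \ref{set}, suppose $\dim Z\geq2$. Then at every non-closed point $\eta\in Z$ some Cartier map for $A$ of bounded weight is surjective. Hence a bounded multiple of $A$ is base point free.
\end{proposition}
\begin{proof}
Put $T=\Spec\sO_{Z,\eta}$ and $\delta=1/100$. Surjectivity is an open condition, so it is enough to treat three cases, in this order:
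\begin{enumerate}
\item[(a)] $\dim Z=3$ and $\dim T=2$;
\item[(b)] $\dim Z=2$ and $\dim T=0$;
\item[(c)] $\dim Z=2$ and $\dim T=1$.
\end{enumerate}
In cases (a) and (c), call a prime divisor over $X$ \emph{special} if its image in $Z$ is the closure of $\eta$.

In case (c), case (b) and Theorem \ref{thm:Fpure} let us assume that $\eta$ lies on a member $D$ of a bounded multiple of $A$. Add to $B$ a multiple of $f^*D$ slightly below the lc threshold over $\eta$, which is at most one. Then some special divisor $E_0$ has coefficient at least $1/(1+\delta)$ in the crepant pullback of $B$. The pair remains klt over $\eta$, though perhaps not elsewhere. In all cases we now have $K_X+B\simq aA$ with $a$ bounded.

\emph{Step 1: Constructing a model.}
Take a log resolution $W$ of $B$ and the special divisors of $X$, containing $E_0$ in case (c). Let $B_W=\sum b_EE$ be the crepant pullback of $B$. Let $\Delta_W$ have coefficient $1$ along special and exceptional divisors, and $\min\{1,(1+\delta)b_E\}$ along the others. Then $K_W+\Delta_W$ is big over $Z$. Run an MMP over $Z$ to reach a minimal model $g\colon(Y,\Delta)\to Z$. By Theorem \ref{thm:cone}, $K_Y+\Delta+6A$ is nef. Let $B_Y$ be the image of $B_W$, and put
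\[
\Gamma=\lfloor\Delta\rfloor,\qquad\Gamma'=101B_Y-100\Delta.
\]
For a bounded integer $c>600+101a$, the divisor
\[
P=cA-(K_Y+\Gamma')\simq100(K_Y+\Delta+6A)+(c-600-101a)A
\]
is nef and big. Over $\eta$ the small coefficients cancel: there $\Gamma'=\Gamma-101G$, where $G=\sum_{E\subset\Gamma}(1-b_E)E$ has positive coefficients along all of $\Gamma$.

\emph{Step 2: $-(K_Y+\Gamma)$ is nef over $\eta$.}
In case (b) the generic fibre is a conic on which $\deg\Gamma\leq2+2\delta$, so $\deg\Gamma\leq2$. Otherwise let $E$ be a curve in the closed fibre of the surface $Y_T\to T$. It is a component of $\Gamma$, and so is regular. Taking degrees over $H^0(E,\sO_E)$, we claim that
\[
(K_Y+\Gamma)\cdot E\leq(K_Y+\Delta)\cdot E\leq2\delta.
\]
In case (c) this holds because $K_Y+\Delta$ is nef over $T$, of degree at most $2\delta$ on the generic fibre. In case (a), $T$ has a rational singularity, so we can contract the other exceptional curves to obtain $Y_T\to Y'\to T$. Let $B'$ be the strict transform of $f_*B$ on $Y'$. Then $(K_{Y'}+E+B')\cdot E=(1-b_E)E^2<0$, so $B'\cdot E\leq2$. As $K_Y+\Delta$ is nef over $T$, the negativity lemma gives
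\[
(K_Y+\Delta)\cdot E\leq(K_{Y'}+E+(1+\delta)B')\cdot E\leq2\delta.
\]
The coefficients of $\Diff_E(\Gamma-E)$ are standard or equal to one. So if $(K_Y+\Gamma)\cdot E$ were positive, it would be at least $1/42>2\delta$.

\emph{Step 3: $(Y_T,\Gamma-\epsilon G)$ is globally $F$-regular for some $0<\epsilon<1$.}
Choose $\epsilon$ so that the non-zero coefficients of $\Gamma_\epsilon=\Gamma-\epsilon G$ are standard and exceed $5/6$. As $\Gamma_\epsilon$ is a convex combination of $\Gamma$ and $\Gamma'$, the divisor $-(K_Y+\Gamma_\epsilon)$ is nef and big over $T$. In case (b), or if $Y_T=T$, we are done by Lemma \ref{lem:Freg} and the remark after it.

Otherwise, add to $\Gamma_\epsilon$ a small effective divisor with general coefficients, supported on the closed fibre, to make the pair log Fano over $T$. Then add a multiple of the fibre in case (c), or of an anti-ample exceptional divisor in case (a), until some coefficient reaches one. By generality only one does. The resulting boundary $E+\Delta'$ lies between $\Gamma_\epsilon$ and $\Gamma$, so the pair is plt. Since $(Y_T,\Gamma)$ is snc where two components meet, $\Diff_E(\Delta')$ has admissible coefficients. Apply Lemma \ref{lem:Freg}(2).

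\emph{Step 4: Producing the Cartier map.}
Choose a small effective divisor $R$ such that $P-R$ is ample and $(Y_T,\Gamma_\epsilon+R)$ is still globally $F$-regular. For large and suitable $q$, the sheaf $g_*\sO_Y(\lfloor(q-1)(P-R)\rfloor)$ is globally generated. Its stalk at $\eta$ contains a Frobenius splitting of $Y_T$, because $\Gamma'\leq\Gamma_\epsilon$ over $\eta$.

A global section defines a $q^{-1}$-linear map $\phi$ on the rational sections of $cA$ over $Y$, whose associated boundary is at least $\Gamma'$. The MMP was crepant for $K_W+B_W$ and did not decrease the log discrepancies of $(W,\Delta_W)$. So the boundary of $\phi$ on $W$ is at least $101B_W-100\Delta_W$. This is non-negative along every non-special divisor of $X$, and along $E_0$.

If $\dim Z=2$, it follows that $\phi$ is regular on the generic fibre, so it preserves the rational sections coming from $Z$. In all cases, every prime divisor of $Z$ is dominated by a divisor along which $\phi$ is regular. Hence $\phi$ induces a Cartier map of weight $c$ on $Z$. The splitting is an $\sO_{Z,\eta}$-linear combination of global sections, so one of these maps is surjective at $\eta$. The last assertion now follows from Theorem \ref{thm:finite}.
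\end{proof}

\section{Fibrations over curves}\label{sec:curve}

Here we treat Setting \ref{set} when $Z$ is a curve. We begin with two substitutes for the canonical bundle formula. The first is a quantitative form of an argument of Witaszek \cite{Wit21}.

\begin{lemma}\label{lem:cbf}
Let $g\colon Y\to W$ be a contraction of normal varieties of relative dimension one. Let $\Delta\geq0$ have non-zero horizontal part, with horizontal coefficients at most one, and suppose $K_Y+\Delta\simq g^*N$. Then there are a finite normal cover $\tau\colon T\to W$ and a number $0\leq\theta\leq1/5$ such that
\[
(1+\theta)\tau^*N-\tau^*K_W-\theta K_T
\]
is $\bQ$-linearly equivalent to an effective divisor.
\end{lemma}
\begin{proof}
Removing a subset of codimension two from $W$ and passing to the minimal resolution, we may assume that $Y$ and $W$ are regular and $g$ is flat. The generic fibre is a smooth conic. For a cover $T$, let $Y'$ be the normalisation of $Y\times_WT$. Then $K_{Y/W}|_{Y'}-K_{Y'/T}$ is effective and vertical.

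Suppose first that the coefficients of $\Delta$ on the geometric generic fibre are at most one. Choose $T$ so that the horizontal part of $\Delta|_{Y'}$ is supported on sections $S_i$. As it has degree two, it is a convex combination of divisors $S_i+S_j$ with $i\neq j$. If $u$ is a coordinate with zero $S_i$ and pole $S_j$, then $du/u$ is a section of $K_{Y'/T}+S_i+S_j$. Indeed, at a vertical divisor a local generator of $\omega_T$ is a uniformiser times a logarithmic form, and logarithmic top forms have at most simple poles. So we can take $\theta=0$.

Otherwise some component $S$ of $\Delta$, with coefficient $b$, is purely inseparable over $W$ of degree $q\geq7$, and $1<bq\leq2$. Let $T$ be its normalisation. Adjunction gives $(K_Y+S)|_T\geq K_T$. The horizontal part of $\frac1qS|_{Y'}$ is a section, and adjunction to this section gives $(K_Y+\frac1qS)|_T\geq\tau^*K_W$. Put
\[
\theta=\frac{b-1/q}{1-b}\leq\frac1{q-2}.
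\]
Then $(1+\theta)b=\frac1q+\theta$. Since $(\Delta-bS)|_T\geq0$, the result follows.
\end{proof}

The second is a variant of Patakfalvi's semi-positivity theorem \cite{Pat14}.

\begin{lemma}\label{lem:semipos}
Let $g\colon Y\to Z$ be a contraction from a normal variety of dimension two or three to a curve, with normal, Gorenstein and $F$-pure geometric generic fibre. If $\Delta\geq0$ is vertical and $g^*N-(K_Y+\Delta)$ is nef, then $\deg K_Z\leq\deg N$.
\end{lemma}
\begin{proof}
Suppose $\gamma=\deg K_Z-\deg N>0$. Let $F$ be the pullback of a $\bQ$-divisor of degree one, and let $H$ be three times a very ample divisor. The trace of the relative Frobenius gives maps
\[
g_*\sO_Y((1-q)K_{Y/Z}+qH)\to F_Z^{e*}g_*\sO_Y(H)\to g_*\sO_Y(qH),\qquad q=p^e.
\]
For $q\gg0$ the image has no base points on the generic fibre. Indeed, on the geometric generic fibre the trace is surjective, and its source is globally generated by Fujita vanishing and Castelnuovo--Mumford regularity.

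Let $H-tF$ be ample, and choose divisors $D_q$ on $Z$ of degree $q(t+\gamma)+O(1)$. By Fujita vanishing on $Y$ and regularity on $Z$, the sheaf
\[
g_*\sO_Y(\lfloor(1-q)(K_{Y/Z}+\Delta)\rfloor+qH-g^*D_q)
\]
is globally generated for $q\gg0$. So $|qH-g^*D_q|$ has vertical base locus, and in the limit $H-(t+\gamma)F$ is nef. Thus $H-(t+\gamma/2)F$ is ample. Repeating this indefinitely is absurd.
\end{proof}

For the rest of the section we are in Setting \ref{set} with $\dim Z=1$. The normalisation of a curve $\Sigma$ is denoted $\Sigma^\nu$. Note that $\deg K_T\geq-2\deg A|_T$ for every regular curve $T$ finite over $Z$.

\begin{lemma}\label{lem:subadj}
Let $g\colon X\to W$ be a contraction over $Z$, and let $\Delta\geq0$ satisfy $K_X+\Delta\simq g^*N$. Suppose that the image in $W$ of the non-lc locus of $(X,\Delta)$ has a component $\Sigma$ which is a curve dominating $Z$, and that $N\cdot\Sigma\leq2A\cdot\Sigma$. Then $\deg K_{\Sigma^\nu}\leq3A\cdot\Sigma$.
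\end{lemma}
\begin{proof}
Apply Lemma \ref{lem:tie} to $B$ and $\Delta$ at the generic point $\eta$ of $\Sigma$, and take a dlt modification $Y$ of the resulting pair. The lc place $S$ lies on $Y$ and dominates $\Sigma$. Over $\eta$, Lemma \ref{lem:tie}(2) and vanishing for surfaces give $H^1(\sO_Y(-S))=0$. So $S\to\Sigma^\nu$ is a contraction, and its generic fibre is a conic. Adjunction gives $K_S+\Delta_S\simq N'|_S$, where $N'$ is a convex combination of $A$ and $N$, and $\Delta_S\geq0$ is klt on the generic fibre. By Lemma \ref{lem:cbf}, $\deg K_{\Sigma^\nu}\leq(\frac{12}5+\frac25)A\cdot\Sigma$.
\end{proof}

\begin{proposition}\label{prop:curve}
There is a finite cover $\Sigma\to Z$ of degree at most $90$, with $\Sigma$ regular and $\deg K_\Sigma\leq72\deg A|_\Sigma$. Hence a bounded multiple of $A$ is base point free.
\end{proposition}
\begin{proof}
Given $\Sigma$, a bounded multiple of $A|_\Sigma$ is free by Theorem \ref{thm:Fpure}, and we conclude by taking norms. To find $\Sigma$, pass to a terminal model and run a $K_X$-MMP over $Z$. Thus we may assume that $X$ is terminal with a Mori fibre structure $g\colon X\to W$ over $Z$. The generic fibre $V$ of $f$ is a regular surface of del Pezzo type.

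\emph{Step 1: The case $\dim W=2$.}
The surface $W$ is $\bQ$-factorial, and its generic fibre over $Z$ is a conic because $H^1(V,\sO_V)=0$. A $K_W$-MMP over $Z$ ends with a surface $W'$ of Picard number two. In this step we divide all intersection numbers by $\deg A$. Let $\xi$ span the extremal ray of the nef cone of $W'$ which does not contain $A$, with $\xi\cdot A=1$. Write $e=\xi^2$ and $K_{W'}\equiv-2\xi+sA$.

Take $T$ and $\theta$ from Lemma \ref{lem:cbf} applied to $(X,B)\to W$, and let $\widetilde T$ be a resolution of $T$. The divisor $K_{\widetilde T}+2\xi$ is pseudo-effective over $Z$. Adding a small ample divisor, running an MMP over $Z$ and using Theorem \ref{thm:cone}, we see that $K_{\widetilde T}+2\xi+6A$ is pseudo-effective. Intersecting the divisor of Lemma \ref{lem:cbf} with $\xi$ now gives $s-2e\leq1+\theta+\theta(6+2e)$. Hence
\[
s\leq\tfrac{12}5(1+e).
\]

If $e>0$, there is a curve $C\equiv r(\xi-eA)$ with $C^2=-r^2e$, where $r$ is the degree of $C$ over $Z$. If $r\leq2$, we are done by Lemma \ref{lem:subadj} applied to $B+2g^*C_W$, where $C_W$ is the strict transform of $C$ on $W$. If $r\geq3$, adjunction gives $rs-r^2e\geq-2r$, so $3e\leq s+2$ and therefore $s\leq20$. This bound also holds if $e=0$. Then $21A-K_{W'}$ is ample, and Lemma \ref{lem:cbf} applied to a general boundary in this class gives $\deg K_Z\leq26\deg A$.

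\emph{Step 2: Preparing the case $W=Z$.}
Now $\rho(X)=2$. By Theorem \ref{thm:dp}(3), $V$ is a geometrically canonical del Pezzo surface, so it is geometrically $F$-pure and $K_V^2\leq9$. As $B\equiv-K_X+A$, some component $S$ of $B$ satisfies
\[
S\equiv d(-K_X+tA)\quad\text{with } d>0 \text{ and } t\leq1.
\]
Put $C=S|_V$. Then $dK_V^2=-K_V\cdot C$ is an integer, and it is an upper bound for $h^0(\sO_{C^\nu})$. If $C$ has multiplicity $\mu\geq\max\{2,d/2\}$ at a point of degree $r$, adjunction on the blow-up gives
\begin{equation}\label{eq:90}
r\mu(\mu-1)\leq C^2-K_V\cdot C\leq9d(d+1),\quad\text{and so}\quad r\leq90.
\end{equation}

\emph{Step 3: The case $d\leq1$.}
If $d<1$, apply Lemma \ref{lem:subadj} to $f$ and $\frac1dS$. Suppose $d=1$. If $C$ is singular, let $\Sigma$ be the closure of a singular point. Apply Lemma \ref{lem:subadj} to the identity of $X$ and $S+\epsilon H$, where $H$ is an ample divisor containing $\Sigma$ but not $S$, and use \eqref{eq:90}. If $C$ is regular, it has genus one, so it is smooth over its field of constants as $p>3$; see \cite{PW22}. Let $S^\nu\to\Sigma\to Z$ be the Stein factorisation of the normalisation of $S$. Then $\Sigma$ has degree at most $9$ over $Z$, and the different on $S^\nu$ is vertical. Lemma \ref{lem:semipos} gives $\deg K_\Sigma\leq\deg A|_\Sigma$.

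\emph{Step 4: The case $d>1$.}
Put $\sigma=\min\{d,2\}\geq10/9$ and $\Delta=\frac\sigma dS$, and consider
\[
M=K_X+\Delta+6A\equiv(\sigma-1)(-K_X)+(\sigma t+6)A.
\]
If $M$ is nef, then so is $72A-K_X$, and we are done by Lemma \ref{lem:semipos}.

Otherwise $M$ is negative on the extremal ray $R$ of $\overline{NE}(X)$ with $A\cdot R>0$. Take a dlt modification $\pi^*(K_X+\Delta)=K_Y+\Delta_Y+E$, and an extremal ray $R'$ of $Y$ mapping onto $R$. Theorem \ref{thm:cone} forces $E\cdot R'<0$, so $R'$ lies in the image of the cone of curves of a component of $E$. This component is exceptional, so its image is a curve $\Sigma$ spanning $R$, along which $(X,\Delta)$ is not lc. In particular $\Delta$ has multiplicity greater than one along $\Sigma$, so \eqref{eq:90} applies. We conclude by Lemma \ref{lem:subadj} for the identity of $X$.
\end{proof}

\section{Numerically trivial divisors}\label{sec:torsion}

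In this section we prove Theorem \ref{thm:torsion}. We work over an algebraically closed field $k$, which we may take to be uncountable. If $X$ is a $\bQ$-factorial threefold of Fano type, then numerically trivial line bundles on a resolution descend to $X$ by Proposition \ref{prop:descent}, and are torsion by Theorem \ref{thm:cone}. So resolutions of $X$ have trivial Albanese variety.

We first need a fact about surfaces, over any $F$-finite separably closed field.

\begin{lemma}\label{lem:K3}
For each $v$ there is $\epsilon>0$ with the following property. Let $S$ be a regular surface with $K_S\equiv0$, and $P$ a nef and big Cartier divisor with $P^2\leq v$. If an effective $\bQ$-divisor $\Xi$ has multiplicity at least one at a closed point $y$, then $P\cdot\Xi\geq\epsilon$.
\end{lemma}
\begin{proof}
Let $S\to S_0$ be the ample model of $P$. The surface $S_0$ is canonical, hence Gorenstein and $F$-pure, and $P$ descends to a Cartier divisor. By Theorem \ref{thm:Fpure}, $m_2P$ is free.

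Fix a large integer $j$. If $P\cdot\Xi$ is small enough in terms of $j$ and $v$, then $\frac1{2v}P-j\Xi$ has positive square and positive degree against $P$, so it is big. We obtain $D\simq\frac1{2v}P$ on $S_0$, with coefficients less than one, whose pullback has multiplicity at least $j$ at $y$. For $q=p^e\gg0$, let $\mathfrak a\otimes\omega_{S_0}$ be the image of the trace map on $F^e_*\sO_{S_0}(K_{S_0}-\lceil qD\rceil)$. The ideal $\mathfrak a$ has finite cosupport. It vanishes to order at least $j-2$ along the blow-up of $y$, which has log discrepancy two. By Serre vanishing and regularity, $\mathfrak a\otimes\sO_{S_0}(K_{S_0}+(2m_2+1)P)$ is globally generated.

On $S$, write a general member of this system as $Q+E$, with $Q$ mobile and $E$ exceptional. Both $Q^2$ and $-E^2$ are at most $(2m_2+1)^2v$. The first bound controls the multiplicity of $Q$ at $y$. The exceptional curves have arithmetic genus zero and are $K_S$-trivial, so they form a basis of simple roots of a finite root system, and their union has multiplicity at most two at $y$. In a root lattice, the coefficients of a vector are bounded in terms of its norm, independently of the rank: for the classical types they are bounded by the $\ell^1$-norm in the standard integral coordinates. So the second bound controls the multiplicity of $E$ at $y$. This is a contradiction once $j$ is large in terms of $v$.
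\end{proof}

\begin{proposition}\label{prop:birbdd}
Let $X$ be a $\bQ$-factorial terminal Fano threefold over $k$ with $\rho(X)=1$ and $(-K_X)^3\leq27$. Then $X$ is birational to a subvariety of projective space of bounded degree.
\end{proposition}
\begin{proof}
Let $F$ be the separable closure of $k(X)$ and $x\in X(F)$ the tautological point. Put $L=-K_X$. Let $t$ be the least positive integer with $\varepsilon(tL,x)>3$, and put $H=tL$. Applying the trace map to sections separating jets, as in \cite{MS14} and Lemma \ref{lem:jets}, shows that $|2H|$ separates general points and tangent vectors. So it is enough to bound $H^3$.

Suppose that $H^3$ can be arbitrarily large. Then $t$ is also large, since $H^3\leq27t^3$. Apply Proposition \ref{prop:boot} on $X_F$ with $a=0$, for the values $15$ and $\nu=15\cdot10^6+2$. The ideal $\fb_{15}$ has a component $Z$ of positive dimension, and $W_\nu$ vanishes to order at least $10^6$ along $Z$. As $H^3>(2\nu)^3$, we have $\fb_\nu\neq0$. So the zero locus of $\fb_\nu$ has dimension one or two.

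\emph{Step 1: Excluding dimension one.}
In this case $Z$ is a curve with $H\cdot Z\leq30^3$, and it is also a component of $\fb_\nu$. Lemma \ref{lem:centre} gives a Cartier map $\psi$ of weight $a=\lceil4t/10^6\rceil+1$ which restricts non-trivially to $Z$. For large $t$ we have $aL\cdot Z<1/2$.

Let $F'=H^0(Z^\nu,\sO_{Z^\nu})$, and take degrees on $Z^\nu$ over $F'$. Put $\Theta=\sum(1-1/r_y)y$, where $r_y$ is the denominator of the $\bQ$-divisor $L|_{Z^\nu}$ at $y$. The map $\psi$ acts on the quotient of $\bigoplus_{m\in\mathbb Z}\sO(mL)$ defined by $Z$. Hence it acts on the normalisation $\bigoplus\sO_{Z^\nu}(\lfloor mL|_{Z^\nu}\rfloor)$, whose canonical divisor is the pullback of $K_{Z^\nu}+\Theta$, as in \cite{Wat91}. So the boundary $\Delta$ of $\psi$ on $Z^\nu$ satisfies
\[
K_{Z^\nu}+\Delta\simq aL|_{Z^\nu},\qquad\Delta\geq\Theta.
\]
Since $0<\deg L|_{Z^\nu}<1$, we have $\deg\Theta\geq1/2$. Therefore $Z^\nu\cong\mathbb P^1_{F'}$ and $\deg(\Delta-\Theta)<2$.

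We claim that $Z$ is regular at $x$. Its conductor at $x$ is preserved by $\psi$ and is disjoint from $\Theta$, so it is at most $\Delta-\Theta$. If non-zero, it is thus one reduced $F'$-point $y$, and the maximal ideals of $x\in Z$ and $y\in Z^\nu$ coincide. Then $[F':F]=\dim_F\fm_x/\fm_x^2\leq3$. This forces $F'=F$ and $\sO_{Z,x}=\sO_{Z^\nu,y}$, a contradiction.

So $F'=F$. For a resolution $Y$ of $X$ we obtain a map $u\colon\mathbb P^1_F\to Y$ with non-zero differential, sending an $F$-point to the tautological point. The derivations of $F/k$ give sections of $u^*T_Y$ which span its fibre at this point. Hence $u^*T_Y$ is nef and contains $\sO(2)$, so $\deg u^*(-K_Y)\geq2$. As $X$ is terminal, this gives $L\cdot Z\geq2$, a contradiction.

\emph{Step 2: Finding a pencil.}
Now some prime divisor of $X_F$ through $x$ has $H$-degree at most $c=(2\nu)^3$. It specialises to a moving family of divisors on $X$, which are linearly equivalent because the Albanese variety is trivial. So there is a pencil without fixed part of class $\beta H$, where $\beta\leq c/H^3$ is arbitrarily small.

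Let $M$ be a component of the generic member, over the separable closure of $k(\mathbb P^1)$. Let $S$ be the minimal resolution of its normalisation, and let $\Xi\equiv\beta H|_S$ be the pullback of a member of the pencil defined over $k$. The pencil has a base curve since $\rho(X)=1$, and $X$ has isolated singularities. So $\Xi$ has a coefficient at least one. Since $X$ is terminal, restricting a resolution of the pencil to its generic fibre gives $K_S=K_X|_S+E$ with $E\geq0$. Adjunction gives $\Delta=\Xi-E\geq0$. Thus
\begin{equation}\label{eq:pencil}
K_S+\tfrac1tH\equiv E,\qquad K_S+\Delta\equiv(\beta-\tfrac1t)H.
\end{equation}

\emph{Step 3: Excluding the pencil.}
Let $Q$ be a nef Cartier divisor on $S$ with $Q\cdot H$ bounded. By \eqref{eq:pencil}, the integer $K_S\cdot Q$ has absolute value less than one, so it is zero. This applies to the mobile part $P$ of the pullback of $|2H|$, which is nef and big with $P^2\leq4c$.

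Run a $(K_S+6P)$-MMP. It is $P$-trivial by Theorem \ref{thm:cone}, so it ends with a regular surface $S'$ on which $K_{S'}+6P$ is nef. The pullback of this divisor is at most $K_S+6P$, so it too may serve as $Q$. Therefore $K_{S'}\cdot P=K_{S'}^2=0$, and $K_{S'}\equiv0$ by the Hodge index theorem.

It follows that $\beta\geq1/t$, so $K_S+\Delta$ is nef. If $S\neq S'$, the negativity lemma shows that the image of $\Delta$ has multiplicity at least one at some point of $S'$. So in every case the image $\Xi'$ of $\Xi$ has such a point. But $P\cdot\Xi'\leq2c\beta$ is arbitrarily small, contradicting Lemma \ref{lem:K3}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:torsion}]
It is enough to bound the torsion subgroup $G$ of the Picard group of a resolution, which is a birational invariant. So we may assume that $X$ is a terminal Mori fibre space of Fano type.

\emph{Step 1: Fibrations.}
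Suppose that $X$ is birational to a Mori fibre space $g\colon Y\to W$ of Fano type with $\dim W>0$. By Proposition \ref{prop:descent}, $G$ comes from $\Pic(W)$. If $W$ is a curve, it is $\mathbb P^1$ and $G=0$.

Let $W$ be a surface. Choose a klt boundary with $K_Y+\Delta\simq g^*N$ and $-N$ ample, and apply Lemma \ref{lem:cbf}. Suppose that $W$ has a smooth minimal model $W_0$, and let $\widetilde T$ be a resolution of $T$ dominating $W_0$. Then $\theta K_{\widetilde T}+K_{W_0}$ has negative degree against an ample divisor from $W$, so $K_{\widetilde T}+5K_{W_0}$ is not pseudo-effective. Extremal rays of smooth surfaces have length at most three, so $\widetilde T$ is covered by $K_{W_0}$-trivial rational curves. As $p>3$, this forces $\kappa(W_0)=0$. So a resolution of $W$ has Kodaira dimension at most zero and trivial Albanese variety. It is birational to a rational, K3 or Enriques surface, and $|G|\leq2$.

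\emph{Step 2: Large volume.}
We may now assume that $\rho(X)=1$. If $(-K_X)^3>27$, some $\Delta_1\simq-K_X$ has multiplicity greater than three at a smooth point, and so is not lc. Apply Lemma \ref{lem:tie} over $\Spec k$, extract $S$, and run a $(-S)$-MMP. It does not contract $S$, and ends with a Mori fibre space of Fano type. Either Step 1 applies, or the base is a point and $G=0$ by Lemma \ref{lem:lift}(2).

\emph{Step 3: Small volume.}
Otherwise Proposition \ref{prop:birbdd} applies. Threefolds of bounded degree form a family of finite type over $\mathbb Z$. By resolution of singularities and Noetherian induction, $X$ is birational to a geometric fibre of one of finitely many smooth projective families. The scheme $\Pic^\tau$ of such a family is of finite type \cite[Section 6]{Kle05}, so its geometric fibres have boundedly many components. Since the Albanese variety is trivial, this bounds $|G|$.
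\end{proof}

\section{Arbitrary ground fields}\label{sec:end}

It remains to remove the standing assumptions on $K$ and $B$ and to collect the cases.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Passing to a small $\bQ$-factorialisation and perturbing $B$, we may assume that $B$ is rational and $L-(K_X+B)$ is ample. Base point freeness is unaffected by field extension, and klt singularities are preserved by separable algebraic extension. So if $K$ is perfect and $L\equiv0$, we may pass to a component of $X_{\overline K}$. There $L$ is torsion by \cite[Theorem 1.1]{Wal}, and Theorem \ref{thm:torsion} bounds its order.

Suppose that $L\not\equiv0$. The pair, the divisor $L$ and a log resolution are defined over a finitely generated subfield of $K$, and the pair is klt over this subfield. Pass to its separable closure, take a component, and take a small $\bQ$-factorialisation again. We are then under the standing assumptions. After adding to $B$ a suitable member of $|L-(K_X+B)|_{\bQ}$, we may assume that $B$ is big and $K_X+B\simq L$.

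By Theorem \ref{thm:cone}, $L$ defines a contraction $f\colon X\to Z$ with $\dim Z\geq1$. By Proposition \ref{prop:descent}, $L\sim f^*A$ for an ample Cartier divisor $A$. A bounded multiple of $A$ is base point free, by Proposition \ref{prop:remove} if $\dim Z\geq2$ and by Proposition \ref{prop:curve} if $\dim Z=1$. Take $m$ to be a common multiple of the finitely many integers which can arise.
\end{proof}

\end{document}
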